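\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{Rational chain connectedness in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
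\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the rational chain connectedness theorem of Hacon and M\textsuperscript{c}Kernan over an algebraically closed field of any characteristic, in every dimension. In particular, a proper birational morphism onto a strongly $F$-regular variety, or onto a klt pair that has a log resolution, has rationally chain connected fibers. The proof works with jets and valuations. It needs no minimal model program, no extension theorem, and no resolution of singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hacon and M\textsuperscript{c}Kernan \cite{HM} proved Shokurov's conjecture that, in characteristic zero, the fibers of a resolution of a klt singularity are rationally chain connected. Their argument depends on an extension theorem for pluricanonical forms. Fujino \cite{Fuj} replaced that theorem by the minimal model program and carried the result over to complex analytic spaces. Both proofs also use weak positivity and the Graber--Harris--Starr theorem, which are sensitive to inseparability. The purpose of this paper is to prove the theorem in every characteristic.

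A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over $X$. Since we do not assume resolution of singularities, we have to specify the non-klt locus.

\begin{defn}\label{def-uklt}
A pair is \emph{uniformly klt} at a closed point $P$ if every nonzero $h\in\cO_{X,P}$ has positive log canonical threshold. That is, there is $\eps>0$ with $A(E)\ge\eps\ord_E(h)$ for all $E$ whose center contains $P$. We denote by $\Nklt(X,\Delta)$ the locus where this fails.
\end{defn}

\begin{rem}\label{rem-uklt}
The set $\Nklt(X,\Delta)$ is closed. It is the usual non-klt locus whenever the pair has a log resolution, and it is empty for strongly $F$-regular pairs (see Section~\ref{sec-proofs}). We do not prove that a klt pair with no known log resolution is uniformly klt.
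\end{rem}

Our main result is the counterpart of \cite[Theorem 1.2]{HM} and \cite[Theorem 1.1]{Fuj}.

\begin{thm}\label{thm-main}
Let $(X,\Delta)$ be a pair over an algebraically closed field of arbitrary characteristic. Let $f\colon X\to S$ be a projective morphism such that $-K_X$ is $f$-big and $-(K_X+\Delta)$ is $f$-nef, and let $g\colon Y\to X$ be proper and birational. Then each connected component of each fiber of $f\circ g$ is rationally chain connected modulo $g^{-1}\Nklt(X,\Delta)$.
\end{thm}

The first corollary is Shokurov's conjecture, together with its global form.

\begin{cor}\label{cor-klt}
Let $(X,\Delta)$ be uniformly klt, for example a klt pair with a log resolution. Let $g\colon Y\to X$ be proper and birational.
\begin{itemize}
\item[(i)] Every fiber of $g$ is rationally chain connected.
\item[(ii)] If $X$ is projective and $-(K_X+\Delta)$ is nef and big, then $Y$ is rationally chain connected.
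\end{itemize}
\end{cor}

By \cite{CP}, this applies to all klt threefolds, including those in characteristic $2$, $3$ and $5$. The next corollary involves no hypothesis on resolutions or on $K_X$.

\begin{cor}\label{cor-freg}
Let $g\colon Y\to X$ be a proper birational morphism in positive characteristic.
\begin{itemize}
\item[(i)] If $X$ is strongly $F$-regular, then every fiber of $g$ is rationally chain connected.
\item[(ii)] If $X$ is projective and globally $F$-regular, then $Y$ is rationally chain connected.
\end{itemize}
\end{cor}

\begin{cor}\label{cor-ext}
Suppose that $(X,\Delta)$ is uniformly klt or that $X$ is strongly $F$-regular. Then every rational map from $X$ to a proper variety without rational curves is a morphism.
\end{cor}

Let us compare these statements with earlier work. Smooth Fano varieties are rationally chain connected in all characteristics \cite{Cam,KMM}, and klt log Fano pairs are rationally connected in characteristic zero \cite{Zha,HM}. For singular threefolds, with restrictions on the characteristic, see \cite{GLP,GNT,Wan}, and see \cite{OPTWX} for mixed characteristic, which we do not treat. Jovinelly, Lehmann and Riedl \cite{JLR} recently proved the case $Y=X$ of Corollary~\ref{cor-freg}~(ii). Rational chain connectedness is not a birational invariant, as the cone over an elliptic curve shows, so the passage to $Y$ is a separate problem. To our knowledge, parts (i) of Corollaries~\ref{cor-klt} and \ref{cor-freg} were open in positive characteristic in every dimension at least four.

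Theorem~\ref{thm-main} follows from a local statement, Theorem~\ref{thm-local}. For a uniformly klt point $P$, its proof has three parts.
\begin{itemize}
\item We construct an extremal divisor $E$ over $P$, a substitute for a Koll\'ar component (Proposition~\ref{prop-extremal}).
\item We join every point of $g^{-1}(P)$ to the center of $E$ by a chain of rational curves (Lemma~\ref{lem-join}).
\item We show that every projective model of $E$ is rationally chain connected (Lemma~\ref{lem-E}). Here Proposition~\ref{prop-horizontal} replaces both weak positivity and the Graber--Harris--Starr theorem.
\end{itemize}

Several ideas are borrowed. Our rational curves come from the divergence of the harmonic sum in the determinant of the Green--Griffiths jet bundles (see \cite{Dem}). The use of this sum to construct rational curves is due to Guo and Xie \cite{GX}, who treated smooth projective varieties in characteristic zero. Our log discrepancy of a valuation is Temkin's K\"ahler seminorm \cite{Tem}; compare \cite{Can}. The extremal problem in Section~\ref{sec-extremal} is modeled on the basis type divisors of \cite{FO} and on the theory of minimizing valuations \cite{Blu,Xu}.

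Throughout, $k$ is an algebraically closed field of characteristic $p\ge0$, and fibers are taken over closed points. A divisor is $f$-big if, locally over $S$, it is $\QQ$-linearly equivalent to the sum of an ample and an effective $\QQ$-divisor. Our reference for rational curves is \cite{Kol}.

\section{Preliminaries}

\begin{defn}[Rational chain connectedness]
A \emph{chain} is a point or a connected finite union of rational curves. A proper scheme $F$ is \emph{rationally chain connected} if any two closed points lie on a chain. It is \emph{rationally chain connected modulo} a closed set $W$ if either it is rationally chain connected or every closed point lies on a chain in $F$ that meets $W$.
\end{defn}

Chains specialize to chains \cite[II.2]{Kol}. In particular, rational chain connectedness can be checked after extending $k$. We recall two further results, valid in all characteristics.

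\begin{thm}[{\cite[IV.5.2]{Kol}}]\label{thm-mrc}
Let $k$ be uncountable and let $V$ be a normal projective variety. There are a dense open set $V^0\subset V$ and a proper surjective morphism $V^0\to Z^0$ with rationally chain connected fibers such that any rational curve in $V$ meeting a very general fiber lies in that fiber.
\end{thm}

\begin{thm}[{\cite{BDPP}, \cite[Theorem 2.22]{FL}}]\label{thm-bdpp}
If a $\QQ$-Cartier divisor on a projective variety is not pseudo-effective, then it has negative degree on the members of a covering family of curves.
\end{thm}

\subsection*{Semivaluations}
A \emph{semivaluation} on a ring $B$ is a real valuation on the quotient of $B$ by a prime ideal, its \emph{kernel}, on which it takes the value $\infty$. It is trivial on $k$. Centers are regarded as closed subsets. We use the topology of pointwise convergence. A closed set on which each $f\in B$ is bounded below is compact. For semivaluations with a center on a given model, having the center inside a given closed subset is an open condition. For a compact set $\cH$, put
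\[
\cH(f):=\min_{v\in\cH}v(f).
\]

Let $B$ be an algebra over a valued field, and let $\cT\subset B\times\RR$ be a set of pairs $(f,c)$ whose first entries generate $B$. The \emph{hull} of $\cT$ is the compact set $\cH$ of semivaluations that extend the valuation of the field and satisfy $v(f)\ge c$ for all $(f,c)\in\cT$. Give these generators the values $c$. Let $\cF(f)$ be the supremum, over all expressions of $f$ as a polynomial in them, of the least value of a term. The spectral radius formula \cite[Theorem 1.3.1]{Ber} says that
\begin{equation}\label{eq-spectral}
\cH(f)=\lim_{e\to\infty}\cF(f^e)/e,
\end{equation}
where both sides are $\infty$ if $\cH$ is empty.

\begin{lem}[Peak points]\label{lem-peak}
Let $\cH$ be a compact set of semivaluations on $B$, and let $\cH(h)<\infty$. There is $u\in\cH$ with $u(h)=\cH(h)$ and with the following property. Given finitely many $f_i\in B$ and real numbers $c_i<u(f_i)$, there is $\varphi\in B$ such that $u(\varphi)<\infty$ and $\cH(\varphi f_i)>u(\varphi)+c_i$ for all $i$.
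\end{lem}

\begin{proof}
Call a nonempty closed set $\mathcal M\subset\cH$ \emph{peaking} if the following holds. For every continuous $\psi\colon\cH\to(-\infty,\infty]$ that is positive on $\mathcal M$, some $\varphi\in B$ has a constant finite value $b$ on $\mathcal M$ and satisfies $v(\varphi)-b+\psi(v)>0$ on $\cH$.

The set $\cH$ is peaking. By compactness, so is the intersection of a totally ordered family of peaking sets. Let $\mathcal M$ be peaking with $\mathcal M(f)<\infty$, and let $\mathcal M'\subset\mathcal M$ be the set where $v(f)$ is minimal. If $\psi>0$ on $\mathcal M'$, then $\psi(v)+e(v(f)-\mathcal M(f))>0$ on $\mathcal M$ for $e\gg0$. If $\varphi$ works for the latter function, then $\varphi f^e$ works for $\psi$. So $\mathcal M'$ is peaking.

Hence a minimal peaking subset of $\{v\mid v(h)=\cH(h)\}$ exists and is a point $u$. Now take $\psi(v)=\min_i(v(f_i)-c_i)$.
\end{proof}

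\subsection*{Log discrepancies}
Let $L$ be a function field of dimension $n$ over $k$, and fix a nonzero rational $r$-canonical form $\omega$. A ring with fraction field $L$ is \emph{good} if it is a localization of a smooth $k$-algebra and $\omega$ has neither zeros nor poles on it. For an $N'$-canonical form $\eta$, put $v(\eta):=\frac1r v(\eta^r/\omega^{N'})$. This also makes sense for regular forms and semivaluations on a good ring. For $x=(x_1,\dots,x_n)$, write $dx=dx_1\wedge\dots\wedge dx_n$ and $d\log x=dx/(x_1\cdots x_n)$.

\begin{defn}[Log discrepancy]
For a valuation $v$ of $L$, put
\[
A(v):=\sup_x\{-v(d\log x)\},
\]
where $x$ runs over the separating transcendence bases. For a semivaluation on a good ring with nonzero kernel, put $A(v):=\infty$.
\end{defn}

Let $B_h$ be good and $v(h)<\infty$. Then
\begin{equation}\label{eq-A}
A(v)\le a\iff v(dx)\ge\textstyle\sum_i v(x_i)-a\quad\text{for all }x\in B^n.
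\end{equation}
For valuations, this follows by expanding $d\log$ of a fraction. If the kernel is nonzero, take \'etale coordinates there with $x_1$ in the kernel. Thus $A$ is lower semicontinuous. The forms $d\log x$ have at most simple poles, and a suitable one has a pole along any given prime divisor $E$. Hence $A(\ord_E)=1+\frac1r\ord_E(\dv\omega)$ is the usual log discrepancy.

We denote by $\partial^{[b]}$, $b\in\mathbb N^n$, the Hasse derivatives with respect to $x$.

\begin{lem}\label{lem-hasse}
Put $\eps=A(v)+v(d\log x)$, and assume $\eps<\infty$. Then
\[
v(x^b\partial^{[b]}f)\ge v(f)-C_0\eps|b|\qquad(f\in L),
\]
where $C_0=\max\{1,np\}$. Conversely, if $v(x_i\partial_if)\ge v(f)-\eps'$ for all $i$ and $f$, then $A(v)+v(d\log x)\le n\eps'$.
\end{lem}

\begin{proof}
Put $D_i=x_i\partial_i$. Replacing $x_i$ by $f$ multiplies $d\log x$ by $D_if/f$. So $D_i$ lowers values by at most $\eps$. If $p=0$, then $x^b\partial^{[b]}=\prod_i\binom{D_i}{b_i}$, and we are done.

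If $p>0$, the projection onto the summand $L^px^a$ of $L$ is $\prod_i(1-(D_i-a_i)^{p-1})$. It lowers values by at most $n(p-1)\eps$. By iteration, for a power $q$ of $p$ the projections onto the summands $L^qx^a$ lower values by at most $n(q-1)\eps$. Choose $|b|<q\le p|b|$. Then $x^b\partial^{[b]}$ acts on each summand by a scalar in $\mathbb F_p$, which gives the inequality.

The converse follows by expanding the Jacobian determinant.
\end{proof}

\subsection*{Polydiscs}
Let $\gamma$ be a semivaluation on a good ring, let $x$ be \'etale coordinates at its kernel, and let $\rho\in\RR^n$. We call $\Pi=(\gamma,x,\rho)$ a \emph{polydisc at $\gamma$}. For $f$ regular at the kernel, put
\[
\Pi(f):=\inf_b\{\gamma(\partial^{[b]}f)+b\cdot\rho\},\qquad
a(\Pi):=\sum_i\rho_i-\frac1r\Pi(dx^r/\omega).
\]
Thus $\Pi(f)$ is the Gauss valuation of the Taylor series $\sum\partial^{[b]}f\,\zeta^b$. Let $\Pi^+(f)$ be the same infimum taken over $b\ne0$. We have
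\begin{equation}\label{eq-cauchy}
\Pi(f)\le\gamma(f),\qquad \Pi(\partial^{[b]}f)\ge\Pi(f)-b\cdot\rho.
\end{equation}
We say that $f$ is a \emph{unit on $\Pi$} if $\Pi^+(f)>\gamma(f)$. In that case $\Pi(f^{\pm1})=\pm\gamma(f)$.

\begin{lem}\label{lem-polydisc}
Let $A(v)<\infty$ and $\eps>0$. There is a polydisc $\Pi$ at $v$ such that $a(\Pi)\le A(v)+2n\eps$ and $v(\partial^{[b]}f)+b\cdot\rho\ge v(f)+\eps|b|$ for all $f$ and $b$.
\end{lem}

\begin{proof}
Choose $x$ with $C_0(A(v)+v(d\log x))\le\eps$, and put $\rho_i=v(x_i)+2\eps$.
\end{proof}

\begin{lem}\label{lem-open}
Let $B\subset L$ be finitely generated and \'etale over $k[x]$, and let $\gamma_0$ be a semivaluation on $B$. Assume that $\gamma_0(\partial^{[b]}f)+b\cdot\rho\to\infty$ as $|b|\to\infty$, for all $f\in B$. Then, for $f\in B$ and $\Pi=(\gamma,x,\rho)$, the functions $\gamma\mapsto\Pi(f)$ and $\gamma\mapsto\Pi^+(f)$ are continuous at $\gamma_0$. The assumption holds if all $\rho_i$ are large.
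\end{lem}

\begin{proof}
Write $B=k[x,y]/(Q)$, where the Jacobian matrix $Q_y$ is square and invertible. Let $y_m$ and $M_m$ be the Taylor polynomials of order $m$ of $y$ and $Q_y^{-1}$. Their Gauss valuations at $\gamma_0$ are bounded below, while those of
\[
Q(x+\zeta,y_m)\quad\text{and}\quad 1-M_mQ_y(x+\zeta,y_m)
\]
tend to $\infty$. For fixed $m$, all these are polynomials with coefficients in $B$, so the estimates persist for $\gamma$ near $\gamma_0$. For large $m$ and such $\gamma$, the iteration $y\mapsto y-M_mQ(x+\zeta,y)$, started at $y_m$, converges. The limit is the Taylor series of $y$, by uniqueness of formal solutions. Its distance from $y_m$ is uniformly small when $m$ is large. This proves continuity. For the last assertion, run the iteration with $m=0$ and $\rho$ large.
\end{proof}

\subsection*{The non-klt locus}
Let $(X,\Delta)$ be a pair with $X=\Spec R$ and $\dv\omega=-r\Delta$, and choose $h\in R$ such that $R_h$ is good. A nontrivial valuation $v\ge0$ on $R$ with $v(h)=0$ has $A(v)>0$, as one sees from \'etale coordinates at its center. For a proper birational morphism $Y\to X$, let $\Nklt_Y$ be the union of the centers on $Y$ of the valuations $v\ge0$ on $R$ with $v(h)=1$ and $A(v)\le0$. By the preceding observation, it does not depend on $h$.

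\begin{lem}\label{lem-nklt}
\begin{itemize}
\item[(i)] The set $\Nklt_Y$ is closed. There is $\eps_0>0$ such that $A(v)\ge\eps_0v(h)$ for every valuation $v\ge0$ on $R$ whose center on $Y$ is not contained in $\Nklt_Y$.
\item[(ii)] Let $P\in\Nklt_X$ be a closed point and let $\eps>0$. There is a divisorial valuation $w$ with center $P$ such that $w(h)=1$ and $A(w)<\eps$.
\item[(iii)] We have $\Nklt_X=\Nklt(X,\Delta)$.
\end{itemize}
\end{lem}

\begin{proof}
The sets $\cH_\eps=\{v\ge0\mid v(h)=1,\ A(v)\le\eps\}$ are compact and consist of valuations. The valuations centered inside the center of $v$ form a neighborhood of $v$. Finitely many such neighborhoods cover $\cH_0$, and then they cover $\cH_\eps$ for some $\eps>0$. This gives (i).

For (ii), take $v\in\cH_0$ whose center contains $P$. We first note that $v$ is a limit of divisorial valuations $\gamma$ with center $P$ and $\gamma(h)=1$. Indeed, a neighborhood of $v$ is given by the positivity of finitely many functions $f^ah^b$, with $a,b\in\mathbb Z$. Take a model, projective over $X$, on which these are morphisms to $\PP^1$. They vanish on the center of $v$, which contains a closed point over $P$. Any $\gamma$ centered at that point will do.

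Take a polydisc $(v,x,\rho)$ as in Lemma~\ref{lem-polydisc} with $a<\eps$. By Lemma~\ref{lem-open}, for $\gamma$ near $v$ the Taylor series of elements of $R$ converge on $\Pi=(\gamma,x,\rho)$. Moreover, $h$, $dx^r/\omega$ and a set of algebra generators of $R$ lying in $\fm_P$ are units on $\Pi$, and $a(\Pi)<\eps$. Increase $\rho$ slightly so that it is rational. Then $f\mapsto\Pi(f)$ defines a valuation $w$ with center $P$ and $w(h)=1$. By \eqref{eq-A} and \eqref{eq-cauchy}, $A(w)\le a(\Pi)$. The Taylor series are algebraic over $k(X)(\zeta)$, on which the Gauss valuation is divisorial. Hence $w$ is divisorial.

Part (iii) follows from (i) and (ii), since $h$ may be replaced by any nonzero multiple.
\end{proof}

\section{Inequalities for Log Discrepancies}

In this section we construct valuations of small log discrepancy from estimates on determinants. We use two kinds of determinants.

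\emph{Wronskians.} Let $N=\binom{m+n}{n}$ and $N'=mN/(n+1)$. The form
\[
W_m(f_1,\dots,f_N):=\det(\partial^{[b]}f_i)_{|b|\le m}\,dx^{N'}
\]
is the wedge product of the principal parts of order $m$ of the $f_i$. So it does not depend on $x$, and $W_m(\varphi f_1,\dots,\varphi f_N)=\varphi^NW_m(f_1,\dots,f_N)$. If $W_1(f_0,\dots,f_n)\ne0$, then by using the coordinates $f_i/f_0$ we get
\begin{equation}\label{eq-wronskian}
W_m(\text{monomials of degree $m$ in }f_0,\dots,f_n)=\pm W_1(f_0,\dots,f_n)^{N'}.
\end{equation}

\emph{Jet determinants.} Fix $\ell\ge1$. The algebra $J$ of $\ell$-jets over a good ring is generated by symbols $d_jf$ of weight $j$, with $d_0f=f$, such that $f\mapsto\sum_{j\le\ell}d_jf\,\tau^j$ is a $k$-algebra homomorphism modulo $\tau^{\ell+1}$. Locally, $J$ is the polynomial ring in the $d_jx_i$ with $j\ge1$. Let $N$ be the rank of its weight $m$ part. Let $N'$ be the sum, over the monomials of weight $m$, of their degrees in the variables $d_1x_1,\dots,d_\ell x_1$.

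A change of coordinates acts on the variables by the Jacobian matrix, up to terms of higher degree. So the wedge product of $N$ elements of weight $m$ is an $N'$-canonical form, and the wedge product of the monomials in the $d_jx_i$ is $\pm dx^{N'}$. The average exponent of $d_jx_i$ in these monomials is asymptotic to $m/(jn\ell)$. Hence
\begin{equation}\label{eq-harmonic}
\lim_{m\to\infty}\frac{N'}{mN}=\frac{H_\ell}{n\ell},\qquad H_\ell:=1+\frac12+\dots+\frac1\ell.
\end{equation}

\begin{lem}\label{lem-det}
Let $D$ be a Wronskian, or a wedge product of $N$ monomials of weight $m$ in symbols $d_jf$. Let $(f_i)$ be the list of all functions occurring in $D$, with repetitions.
\begin{itemize}
\item[(i)] For a polydisc $\Pi$, we have $\Pi(D/dx^{N'})\ge\sum\Pi(f_i)-N'\sum\rho_i$.
\item[(ii)] If $A(v)<\infty$, then $v(D)\ge\sum v(f_i)-N'A(v)$.
\item[(iii)] Let $\Spec R$ be a normal variety on which $\dv\omega\le0$. If $D_1,\dots,D_r$ are such determinants, of the same type and formed from elements of $R$, then $D_1\cdots D_r/\omega^{N'}\in R$.
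\end{itemize}
\end{lem}

\begin{proof}
By Taylor's formula, $d_jf=\sum_b\partial^{[b]}f\cdot Q_{b,j}$, where $Q_{b,j}$ is an integral polynomial, homogeneous of degree $b_i$ in $d_1x_i,\dots,d_\ell x_i$. So (i) follows from \eqref{eq-cauchy} by expanding the determinant. Lemma~\ref{lem-polydisc} then gives (ii). The function in (iii) is regular on the smooth locus, hence everywhere.
\end{proof}

The definition of $A$, together with Lemmas~\ref{lem-hasse}, \ref{lem-polydisc} and \ref{lem-det}, remains valid over an algebraically closed ground field with a nontrivial valuation. We use this in Section~\ref{sec-extremal}.

\begin{lem}\label{lem-bracket}
Let $B_h$ be good and let $\cH$ be a compact set of semivaluations on $B$ with $\cH(h)<\infty$. Assume that
\[
u(dy)\ge\textstyle\sum_i\cH(y_i)-a
\]
for all $y\in B^n$ and all $u\in\cH$ with $u(h)<\infty$. Then $\cH$ contains a valuation $u$ with $A(u)\le a$.
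\end{lem}

\begin{proof}
Let $u$ be as in Lemma~\ref{lem-peak}. Take $x\in B^n$, $c_i<u(x_i)$ and $\eps>0$. Choose $\varphi$ with $\cH(\varphi)>u(\varphi)-\eps$ and $\cH(\varphi x_i)>u(\varphi)+c_i$. For $y=\varphi^ex$, we have $dy=\varphi^{en}(dx+e\eta)$ with $\eta$ independent of $e$. The hypothesis gives $u(dx+e\eta)\ge\sum c_i-n\eps-a$ for $e=1,2$. The same bound follows for $u(dx)$, and we conclude by \eqref{eq-A}.
\end{proof}

The next proposition is the basic tool of this paper.

\begin{prop}\label{prop-jet}
Let $B_h$ be good, let $\cH$ be the hull of $\cT\subset B\times\RR$, and let $u\in\cH$ satisfy $u(h)<\infty$. For a monomial $\sigma=\prod d_{j_i}f_i$ with $(f_i,c_i)\in\cT$ and $j_i\ge1$, put $c(\sigma)=\sum c_i$. Assume that for every finite $T\subset\cT$ there is a constant $C$ such that, for every $\ell$,
\begin{equation}\label{eq-hyp}
u(\sigma_1\wedge\dots\wedge\sigma_N)\ge\sum c(\sigma_i)-N'a-mN\Bigl(\frac C\ell+o(1)\Bigr)
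\end{equation}
as $m\to\infty$, uniformly for monomials $\sigma_i$ of weight $m$ formed from $T$. Let $y\in B^n$ and $b\in\RR^n$ satisfy $\sum b_i>u(dy)+a$.
\begin{itemize}
\item[(i)] There is $w\in\cH$ such that $w\le u$ on $B$ and $w(y_i)\le b_i$ for some $i$.
\item[(ii)] Suppose that $B$ is finitely generated and $\cT=\{(f,v_0(f))\mid f\ne0\}$, where the valuation $v_0$ is centered at a closed point $P$. Let $Y$ be the blow-up of an ideal $\fs\ni h$, and let $F$ be its fiber over $P$. Then $w$ can be chosen so that every closed point of the center of $u$ on $Y$ is joined to the center of $w$ by a chain in $F$.
\end{itemize}
\end{prop}

\begin{proof}
\setcounter{step}{0}
Put $\beta=\sum b_i-u(dy)-a>0$ and $\lambda_\ell=\beta H_\ell/(2n\ell)$. Note that $\ell\lambda_\ell\to\infty$.

\begin{step}
We first find a jet. Take $T$ so large that the algebra $k[T]$ generated by its first entries contains the $y_i$. Let $\kappa$ be the residue field at the kernel of $u$, valued by $u$. Since $u(dy)<\infty$, we have $J\otimes\kappa=\kappa[d_jy_i]$. On this $\kappa$-algebra, let $\cH'$ and $\cF'$ be defined by the pairs $(d_jf,c)$ with $(f,c)\in T$ and $1\le j\le\ell$.

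Suppose that $\cH'(d_jy_i)>b_i-j\lambda_\ell$ for all $i,j$. By \eqref{eq-spectral},
\[
\cF'\Bigl(\prod(d_jy_i)^{e_{ij}}\Bigr)\ge\sum e_{ij}(b_i-j\lambda_\ell)-O(1).
\]
Expand the $N$ monomials of weight $m$ in the $d_jy_i$ accordingly, and take their wedge product. By multilinearity and \eqref{eq-hyp},
\[
N'u(dy)\ge N'\sum b_i-N'a-mN\Bigl(\lambda_\ell+\frac C\ell+o(1)\Bigr).
\]
By \eqref{eq-harmonic}, this means $\ell\lambda_\ell\le C$, which fails for large $\ell$. So for large $\ell$ there is $\gamma\in\cH'$ with $\gamma(d_jy_i)+j\lambda_\ell\le b_i$ for some $i,j$.
\end{step}

\begin{step}
We prove (i). For $f\in k[T]$, put
\[
w_{T,\ell}(f)=\min_{0\le j\le\ell}\{\gamma(d_jf)+j\lambda_\ell\}\le u(f).
\]
Let $w$ be the limit along an ultrafilter for which $T$ exhausts $\cT$ and $\ell\to\infty$. For fixed $f$, the numbers $\gamma(d_jf)$ are bounded below independently of $j$, $\ell$ and large $T$. So if $w(f)<\infty$, the minimum is attained only at indices $j\le\ell/2$, for almost all $(T,\ell)$. Gauss's lemma now shows that $w$ is multiplicative. It is therefore a semivaluation with the required properties.
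\end{step}

\begin{step}
We prove (ii). For large $T$, we have $\gamma(d_jf)\ge0$ for $f\in B$, with strict inequality for $f\in\fm_P$. Write $\fs=(s_0,\dots,s_q)$. Then $F\subset\PP^q$ is cut out by finitely many forms $Q$ with $Q(s)\in\fm_P\fs^{\deg Q}$.

View $\gamma$ as a point over an algebraically closed valued field with value group $\RR$. Let $S_i=\sum_{j\le\ell}d_js_i\,\tau^j$ be the resulting polynomials, and let $\gamma_\lambda$ be the Gauss valuation with $\gamma_\lambda(\tau)=\lambda\ge\lambda_\ell$. Then $\gamma_\lambda(S):=\min\gamma_\lambda(S_i)\le u(\fs)$. The relations among elements of $B$ hold for their jets modulo $\tau^{\ell+1}$, and the error has value at least $\ell\lambda_\ell$. So for large $\ell$ we have $\gamma_\lambda(Q(S))>\deg Q\cdot\gamma_\lambda(S)$ for all $\lambda\ge\lambda_\ell$. Thus the initial form of the vector $S$ defines a morphism $\PP^1\to F$ over the residue field.

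As $\lambda$ decreases, this morphism is constant except at the finitely many slopes of the Newton polygon of $S$. At a slope, it joins the two neighboring constant values. We obtain a chain from a point over the generic point of the center of $u$ to the image of the morphism for $\lambda=\lambda_\ell$.

If a form $Q'$ vanishes on the center of $w$, then $w(Q'(s))>\deg Q'\cdot w(\fs)$. It follows that $\gamma_{\lambda_\ell}(Q'(S))>\deg Q'\cdot\gamma_{\lambda_\ell}(S)$ for almost all $(T,\ell)$. Apply this to finitely many equations of the center of $w$. Then the chain ends in that center, and (ii) follows by specialization.\qedhere
\end{step}
\end{proof}

Proposition~\ref{prop-jet}~(i) and Lemma~\ref{lem-bracket} give the following.

\begin{cor}\label{cor-jet}
Suppose that $\cH(h)<\infty$ and that \eqref{eq-hyp} holds for every $u\in\cH$ with $u(h)<\infty$. Then $\cH$ contains a valuation with $A\le a$.
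\end{cor}

\section{Fibrations without Horizontal Rational Curves}\label{sec-horizontal}

This section provides our substitute for weak positivity. We fix the following data.

Let $B_0\subset L$ be a finitely generated algebra such that $B=(B_0)_h$ is good. Let $Z=\PP^d$, and let $V\subset\PP^{d'}\times Z$ be a projective variety that dominates $Z$, with $k(V)\subset L$. Let $s_{\alpha i}\in B_0$ be units of $B$ whose ratios are those of the Segre coordinates of $V$. Thus $z_i=s_{\alpha i}/s_{\alpha0}$ are the coordinates of $Z$. We assume:
\begin{itemize}
\item[(H)] Let $\PP^1\to V$ be a morphism over an extension field of $k$. If the composite $\PP^1\to Z$ sends $0$ to a point over the generic point of $Z$, then the composite is constant.
\end{itemize}

Let $\Gamma$ be a smooth projective curve over an algebraically closed field $k_1\supset k$, with a $k$-embedding $L\subset k_1(\Gamma)$. Degrees on finite covers of $\Gamma$ are always divided by the degree of the cover. For a nonzero torsion-free coherent sheaf $\cE$ on $Z$, let $\mu(\cE)\in\RR$ be the infimum of the degrees of the invertible quotients of its pull-backs to finite covers of $\Gamma$. Passing to a quotient does not decrease $\mu$. Tensor products of nef bundles are nef (see \cite{Bar} for $p>0$), so $\mu$ is superadditive on tensor products.

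Let $\cE_1,\dots,\cE_q$ be nonzero coherent $\cO_Z$-submodules of $L$. For $\chi=(m,e_1,\dots,e_q,\nu)\in\mathbb N^{q+2}$, let $\cJ_\chi$ be the coherent $\cO_Z$-module spanned by the $\ell$-jet monomials of weight $m$ that have
\begin{itemize}
\item exactly $e_i$ factors $d_jf$ with $f$ a local section of $\cE_i$,
\item exactly $\nu$ factors $d_js_{\alpha i}$, and
\item any number of factors $d_j\phi$ with $\phi$ a local section of $\cO_Z$.
\end{itemize}
Here $j=0$ is allowed. Choose $\delta\ge2$ such that $V$ is cut out by forms of degree at most $\delta$ in the Segre embedding.

\begin{lem}\label{lem-slope}
Put $\lambda(\chi)=\sum e_i\mu(\cE_i)-2|\mu(\Omega_Z)|\,m/\ell$. For fixed $\ell$ and for $\chi$ in the cone $\ell\nu\ge\delta m$, we have
\[
\mu(\cJ_\chi)\ge\lambda(\chi)-o(|\chi|).
\]
\end{lem}

\begin{proof}
\setcounter{step}{0}
The external direct sum $\cJ=\bigoplus_\chi\cJ_\chi$ is a graded $\cO_Z$-algebra of finite type.

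\begin{step}
Let $\xi$ be a $k(Z)$-algebra homomorphism from the generic stalk of $\cJ$ to the function field of a finite cover of $\Gamma$. Suppose that $\xi(\cJ_\chi)\ne0$, with $\chi$ in the cone. We show that the fractional ideal generated by $\xi(\cJ_{t\chi})$ has degree at least $t\lambda(\chi)$ for sufficiently divisible $t$. It is enough to find a nonzero subsheaf of such degree.

Suppose that $m=0$, or that $\xi$ kills $d_j\phi$ for all $\phi\in k(Z)$ and $j\ge1$. Then a monomial on which $\xi$ is nonzero depends $\cO_Z$-linearly on its entries from the $\cE_i$. It gives a nonzero map from $\bigotimes\cE_i^{\otimes e_i}$, and we are done.

Otherwise $\nu>0$. Let $o\ge1$ be the least index with $\xi(d_ok(Z))\ne0$. For $e_i>0$, let $o_i\ge0$ be the least index with $\xi(d_{o_i}\cE_i)\ne0$. By the Leibniz rule, $\xi d_o$ is a derivation of $\cO_Z$, and $\xi d_{o_i}$ is $\cO_Z$-linear on $\cE_i$. Let $j_0$ be the order and $j_1$ the degree of the nonzero vector $S$ of polynomials $S_{\alpha i}=\sum_j\xi(d_js_{\alpha i})\tau^j$. Since $\xi(\cJ_\chi)\ne0$, we have
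\[
m':=m-\sum e_io_i-\nu j_0\ge0.
\]
Consider products of $te_i$ factors $d_{o_i}\cE_i$ and $t\nu$ factors $d_{j_0}s$ on which $\xi$ is nonzero. We must raise their weight by $tm'$.

If $o>\ell/2$, we multiply by $tm'/o$ factors $d_o\phi$. This lowers the bound on the degree by at most $2t|\mu(\Omega_Z)|m/\ell$, as required.

If $o\le\ell/2$, we claim that $j_1>\ell/\delta$. Suppose not. The equations of $V$ vanish on $S$ modulo $\tau^{\ell+1}$, so they vanish identically. Thus $S$ defines a morphism $\PP^1\to V$. Write $z_i(\tau)=\sum\xi(d_jz_i)\tau^j$. Then $S_{\alpha i}\equiv z_i(\tau)S_{\alpha0}$ modulo $\tau^{\ell+1}$. Some $S_{\alpha0}$ is nonzero, of order at most $\ell/2$. Hence $z_i(\tau)$ agrees with $S_{\alpha i}/S_{\alpha0}$ up to order $\ell/2$. These quotients are constant by (H), which contradicts $o\le\ell/2$.

The claim gives $\nu j_1\ge m$, so $m'\le\nu(j_1-j_0)$. We can therefore reach weight $tm$ by replacing some of the factors $d_{j_0}s$ by $d_{j_1}s$. These are global sections, so the bound on the degree is unchanged.
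\end{step}

\begin{step}
Fix $\eps>0$ and a rational linear function $\lambda'$ with $\lambda-2\eps|\chi|\le\lambda'\le\lambda-\eps|\chi|$. Let $\mathcal A$ be the sum of the $\cJ_\chi$ over the cone. It is of finite type. Pull it back to a suitable finite cover of $\Gamma$, remove torsion, and twist the $\chi$-part by the multiple of a fixed point that has degree $-\lambda'(\chi)$. Grade the result by $|\chi|$.

A horizontal curve in its $\Proj$ gives a homomorphism that is nonzero on some $\cJ_\chi$ with $\chi\ne0$. Its restriction to $\bigoplus_t\cJ_{t\chi}$ extends to $\cJ$ after a finite field extension, because this subalgebra is a direct summand. By Step~1, $\cO(1)$ minus a positive multiple of a fiber is nef. Since $\cO(1)$ is relatively ample, it is ample by Kleiman's theorem. So the graded pieces of large divisible degree are globally generated. The algebra is finite over a Veronese subalgebra generated by one of them. Hence $\mu(\cJ_\chi)\ge\lambda'(\chi)-O(1)$.\qedhere
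\end{step}
\end{proof}

A polydisc $\Pi$ at a semivaluation $\gamma$ of $B$ is \emph{admissible} if $\Pi>-\infty$ on $B_0$, $a(\Pi)<\infty$, and there is $j$ such that $\Pi(z_i/z_j)\ge0$ for all $i$. The last condition implies that $\Pi\ge0$ on the local ring of $Z$ at the center of $\gamma$. If $\gamma\ge0$ on $B$, we can take $\rho=0$ and \'etale coordinates at the center. This \emph{standard} polydisc is admissible, is nonnegative on $B$, and has $a(\Pi)=0$.

\begin{prop}\label{prop-horizontal}
For each closed point $c\in\Gamma$, let $\Pi_c$ be an admissible polydisc at $\gamma_c:=\ord_c|_L$, standard for almost all $c$. Then there is a valuation $u$ of $L$ such that $A(u)\le\sum_ca(\Pi_c)$,
\[
u(f)\ge\sum_c\Pi_c(f)\quad(f\in B_0),\qquad
u(s_{00})\ge\deg_\Gamma\cO_Z(1)+\sum_c\min_i\Pi_c(s_{0i}).
\]
\end{prop}

\begin{proof}
Put $a=\sum a(\Pi_c)$ and $B'=B\cdot k(Z)$, a good ring. For a nonzero coherent $\cO_Z$-submodule $\cE\subset B'$, let $\Pi_c(\cE)$ be the infimum of $\Pi_c$ on the stalk of $\cE$ at the center of $\gamma_c$. Call $\cE$ \emph{bounded} if $\Pi_c(\cE)>-\infty$ for all $c$ and $\Pi_c(\cE)\ge0$ for almost all $c$. In that case put
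\[
c(\cE):=\mu(\cE)+\sum_c\Pi_c(\cE).
\]
The fractional ideal generated by $\cE$ on $\Gamma$ has degree $-\sum\gamma_c(\cE)$, and $\Pi_c\le\gamma_c$. So the sum is finite and $c(\cE)\le0$.

Let $\cT$ consist of the pairs $(f,c(\cE))$, where $\cE$ is bounded and $f$ lies in its generic stalk. The algebra $B_1$ generated by these $f$ contains $B_0$ and $k(Z)$, so $(B_1)_h=B'$. The hull $\cH$ of $\cT$ contains the trivial valuation. By considering $\cO_Zf$ and $\sum_i\cO_Zs_{0i}\simeq\cO_Z(1)$, we see that every member of $\cH$ satisfies the last two inequalities of the proposition. By Corollary~\ref{cor-jet}, it remains to verify \eqref{eq-hyp} for $u\in\cH$ with $u(h)<\infty$.

Let $T=\{(f_i,c(\cE_i))\}$, and let $\sigma_1,\dots,\sigma_N$ be monomials of weight $m$ formed from $T$, with nonzero wedge product. Put $\nu=\lceil\delta m/\ell\rceil$. Then $s_{00}^\nu\sigma_l$ lies in the generic stalk of $\cJ_{\chi_l}$, where $\chi_l$ is in the cone of Lemma~\ref{lem-slope} and $|\chi_l|=O(m)$. Let $\mathcal D\subset B'$ be the image of $(\bigotimes_l\cJ_{\chi_l})^{\otimes r}$ under the map that multiplies the $r$ wedge products and divides by $\omega^{N'}$. By Lemma~\ref{lem-det}~(i), $\mathcal D$ is bounded. Together with Lemma~\ref{lem-slope}, the same estimate gives
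\[
\frac1rc(\mathcal D)\ge\sum_lc(\sigma_l)-N'a+N\nu\sum_c\min_{\alpha,i}\Pi_c(s_{\alpha i})-mN\Bigl(\frac{2|\mu(\Omega_Z)|}{\ell}+o(1)\Bigr).
\]
By the definition of $\cH$, the left side is at most $u(\sigma_1\wedge\dots\wedge\sigma_N)+N\nu\,u(s_{00})$. Since $u(s_{00})<\infty$ and $\nu=\delta m/\ell+O(1)$, we obtain \eqref{eq-hyp}.
\end{proof}

\section{An Extremal Divisor}\label{sec-extremal}

Let $(X,\Delta)$ be a pair with $X=\Spec R$, $\dv\omega=-r\Delta$ and $n=\dim X\ge2$. Let $P$ be a closed point with ideal $\fm$.

We first fix notation for a prime divisor $E$ over $X$ with center $P$. Choose a uniformizer $t$ and units $x_2,\dots,x_n$ that lift a separating transcendence basis of $k(E)$. This identifies the completion of $k(X)$ with $k(E)((t))$. Write $\bar f$ for the leading term of $f$. The graded algebra $G:=\gr_ER$ is spanned by the $\bar f$ with $f\in R$. It has $G_0=k$ and fraction field $L:=k(E)(t)$.

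Put $\eta=d\log(t,x_2,\dots,x_n)$ and write $\omega=\phi\,\eta^r$, so that $\ord_E\phi=rA(E)$. Log discrepancies on $L$ are taken with respect to $\bar\omega:=\bar\phi\,\eta^r$. For a valuation $u$ of $L$ and $\beta\in\RR$, define a valuation $u^{[\beta]}$ of $L$ by
\[
u^{[\beta]}\Bigl(\sum a_jt^j\Bigr):=\min_j\{u(a_jt^j)+\beta j\}\qquad(a_j\in k(E)).
\]

\begin{lem}\label{lem-lift}
Let $u$ be a valuation of $L$ with $A(u)<\infty$.
\begin{itemize}
\item[(i)] We have $A(u^{[\beta]})\le A(u)+\beta A(E)$.
\item[(ii)] For small $\delta>0$, there are valuations $u_\delta$ of $k(X)$ with $A(u_\delta)\le A(E)+\delta A(u)$. They can be chosen so that, for each $f\ne0$, we have $u_\delta(f)=\ord_E(f)+\delta u(\bar f)$ once $\delta$ is small enough.
\end{itemize}
\end{lem}

\begin{proof}
Let $A_\eta$ denote the log discrepancy with respect to $\eta$. Given $\eps>0$, Lemma~\ref{lem-hasse} provides a basis $x'$ of $k(E)$ whose derivations $x'_i\partial'_i$ lower $u|_{k(E)}$ by at most $\eps$. These derivations and $t\partial_t$ then lower $u^{[\beta]}$ by at most $\eps$. By the converse part of that lemma,
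\[
A_\eta(u^{[\beta]})\le n\eps-u(d\log(t,x')/\eta)\le n\eps+A_\eta(u).
\]
This gives (i). The derivations extend to the completion of $L$. So the same bound holds on any finite separable extension of $L$ inside that completion.

The compositum of $k(X)$ and $L$ in $k(E)((t))$ is a finite separable extension $L(y)$. After subtracting a truncation from $y$ and dividing by a power of $t$, we may assume that $\ord_ty>0$ and that the irreducible equation of $y$ is
\[
y=\sum_{i\ne1}q_iy^i,\qquad q_i\in L,\quad\ord_tq_i\ge1.
\]
Put $u_\delta=(\delta u)^{[1]}$ on $L$. For small $\delta$, we have $u_\delta(q_i)\ge1/2$. Hence the iterates $y_m\in L$ of this equation, starting from $0$, converge for $u_\delta$ as well as for $\ord_t$. This embeds $L(y)$ in the $u_\delta$-completion of $L$, with $u_\delta(y-y_m)\ge m/2$.

The formula for $u_\delta(f)$ is clear on $L$. It follows on $L(y)$ by replacing $y$ with $y_m$ for large $m$. On the subfield $k(X)$, the first paragraph gives $A_\eta(u_\delta)\le\delta A_\eta(u)$. Adding $\frac1ru_\delta(\phi)$ proves (ii).
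\end{proof}

\begin{prop}\label{prop-extremal}
Assume that $\Nklt(X,\Delta)=\emptyset$. After replacing $k$ by an uncountable algebraically closed extension, there are a prime divisor $E$ with center $P$ and a finite set $\Xi\subset G$ of homogeneous elements with the following properties.
\begin{itemize}
\item[(1)] If a valuation $u$ of $k(X)$ satisfies $u\ge\ord_E$ on $R$ and $A(u)\le A(E)$, then $u=\ord_E$.
\item[(2)] Let $G'\subset G$ be a graded subalgebra containing $\Xi$. If a valuation $u$ of $L$ is nonnegative on $G'$ and positive on some nonzero homogeneous element of $G'$, then $A(u)>0$.
\end{itemize}
\end{prop}

\begin{proof}
\setcounter{step}{0}
Let $k[x]\subset R$ be a separable Noether normalization. Choose $h\in\fm$ such that $R_h$ is good and the $x_i$ and $dx^r/\omega$ are units of $R_h$.

Let $\KK\supset k$ be an algebraically closed valued field, possibly trivially valued, with valuation ring $\KK^\circ$. A \emph{$\KK$-valuation} is a valuation $u$ on $R\otimes\KK$ that extends the valuation of $\KK$, is nonnegative on $R$, and has $A(u)<\infty$. Here $A$ is computed over $\KK$. By Lemma~\ref{lem-nklt}, $A(u)\ge A(u|_R)\ge\eps_0u(h)$. So Lemma~\ref{lem-hasse} gives $u(\partial^{[b]}f)\ge u(f)-C|b|A(u)$, with $C$ independent of $\KK$ and $u$.

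If $f\in\KK^\circ[x]$ has nonzero reduction of degree $e$, then $u(\partial^{[b]}f)=0$ for some $b$ with $|b|=e$. Hence
\begin{equation}\label{eq-izumi}
u(f)\le CeA(u).
\end{equation}

\begin{step}
We set up the extremal problem. Let $U$ be the span of the monomials $x^b$ with all $b_i<Q$, and put $M=\dim U=Q^n$. For a $\KK$-valuation $u$ and a basis $f=(f_i)$ of $U\otimes\KK^\circ$, put
\[
\psi(u,f):=u(\fm)+\frac{\eps}{QM}\sum_iu(f_i).
\]
By \eqref{eq-izumi}, the second term is at most $\eps nCA(u)$. Fix $\eps>0$ with $\eps nC<v_1(\fm)/A(v_1)$ for some divisorial valuation $v_1$ centered at $P$. Let $\theta$ be the supremum of $\psi/A$ over all \emph{trivially valued} $\KK$, all nontrivial $\KK$-valuations and all bases. Then $\theta\le C':=1/\eps_0+\eps nC$, a bound independent of $Q$. Choose $Q$ and an integer $e$ with
\begin{equation}\label{eq-choice}
e^{n-1}\le M/2,\qquad \eps e>4nC'Q.
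\end{equation}

Call $(v,f)$ \emph{extremal} if it attains $\theta$. By the choice of $\eps$, an extremal valuation has center $P$. To see that one exists, take a maximizing sequence with $A=1$, and pass to the limit over the ultraproduct of the fields. The limit has $v(h)\le1/\eps_0$ and $\psi=\theta$, and $A\le1$ by \eqref{eq-A}. So it is extremal. We replace $k$ by this ultraproduct, which is uncountable.
\end{step}

\begin{step}
We show that $\psi(u,f)\le\theta A(u)$ for \emph{every} $\KK$.

Let $k'$ be the residue field of $\KK$, and write $\tilde\varphi\in R\otimes k'$ for the reduction of $\varphi\in R\otimes\KK^\circ$. Let $\cH$ be the hull of the pairs $(\tilde\varphi,u(\varphi))$ with $\varphi\ne0$. Suppose that $\tilde\varphi=h^j$. The norm of $\varphi$ lies in $\KK^\circ[x]$, is a multiple of $\varphi$ in $R\otimes\KK^\circ$, and reduces to the $j$-th power of the norm of $h$. So $u(\varphi)=O(j)$ by \eqref{eq-izumi}. Hence $\cH(h)<\infty$ by \eqref{eq-spectral}.

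Let $D$ be a jet determinant formed from elements of $R\otimes\KK^\circ$. By Lemma~\ref{lem-det}~(iii), $D^r/\omega^{N'}$ lies in $R\otimes\KK^\circ$, and its formation commutes with reduction. So Lemma~\ref{lem-det}~(ii) gives \eqref{eq-hyp} on $\cH$, with $a=A(u)$ and no error term. By Corollary~\ref{cor-jet}, $\cH$ contains a valuation $v$ with $A(v)\le A(u)$. Then $\psi(u,f)\le\psi(v,\tilde f)\le\theta A(u)$.
\end{step}

\begin{step}
Let $(v,f)$ be extremal. We show that the initial forms of the $f_i$ in $\gr_vR$ generate an algebra of dimension $n$.

Let $I\subset k[Y_1,\dots,Y_M]$ be their ideal of relations. It is prime and homogeneous for the weights $v(f_i)$. Suppose that its zero set has dimension less than $n$. Let $\KK$ be an algebraically closed valued extension of $(k(X),v)$ with value group $\RR$, and choose a multiplicative section $\lambda\mapsto\pi^\lambda$. Put
\[
y_i=f_i\otimes\pi^{-v(f_i)}\in R\otimes\KK,\qquad \xi_i=f_i\pi^{-v(f_i)}\in\KK^\circ.
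\]
A weighted homogeneous polynomial over $k$ vanishes at the reduction $\tilde\xi$ exactly when it lies in $I$. By the Jacobian criterion, $\tilde\xi$ is a smooth point of the zero set of $I$. So $I+\fm_{\tilde\xi}^e$ has colength at most $e^{n-1}\le M/2$. Choose a basis $l_1,\dots,l_M$ of the linear forms over $\KK^\circ$ such that at least half of the $\tilde l_j$ lie in this ideal.

For $\rho_0>0$, take the polydisc of Lemma~\ref{lem-polydisc} at $v$ with parameter $\rho_0$. Taylor expansion embeds $R\otimes\KK$ in $\KK[[\zeta]]$, and the Gauss valuation of the polydisc defines a $\KK$-valuation $u$. It satisfies
\[
u|_R=v,\qquad A(u)\le A(v)+2n\rho_0,\qquad u(y_i-\xi_i)\ge\rho_0.
\]
If $\tilde l_j\in I+\fm_{\tilde\xi}^e$, then $l_j$ is a sum of three polynomials over $\KK^\circ$. The first lies in $(Y-\xi)^e$, the second in the ideal generated by $I$, and the third reduces to zero. At $y$, the last two have values bounded below by a positive constant independent of $\rho_0$. So $u(l_j(y))\ge e\rho_0$ for small $\rho_0$. For the other $j$, we have $u(l_j(y))\ge0$.

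Apply the elementary divisor theorem to $U\otimes\KK^\circ$ and the lattice spanned by the $l_j(y)\pi^{-u(l_j(y))}$, on which $u\ge0$. We get a basis $f'$ of $U\otimes\KK^\circ$ with
\[
\sum u(f'_j)\ge\sum v(f_i)+\sum u(l_j(y))\ge\sum v(f_i)+\tfrac12Me\rho_0.
\]
Step~2 now gives $\eps e\rho_0/(2Q)\le2n\theta\rho_0$. This contradicts \eqref{eq-choice}.
\end{step}

\begin{step}
We construct $E$. By Step~3, an extremal valuation $v$ is Abhyankar. Abhyankar valuations over $k$ admit local uniformization: by \cite[Theorem 1.1]{KK}, $v$ is monomial with respect to regular parameters at a smooth point of some model, with rationally independent weights.

Vary the weights slightly. The value of any fixed function varies linearly, and so does $A$. Hence the valuation stays centered at $P$, and $\theta A-\psi$ is a nonnegative linear function that vanishes at $v$. It therefore vanishes identically. Taking rational weights, we find an extremal pair $(\ord_E,f)$.
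\end{step}

\begin{step}
We prove (1) and (2). If $u$ is as in (1), then $(u,f)$ is extremal and $u(f_i)=\ord_E(f_i)$. By Step~3, the image of the natural map $G\to\gr_uR$ has transcendence degree $n$. So the map is injective, which means $u=\ord_E$.

Let $\Xi$ consist of the $\bar f_i$ and the leading terms of a set of algebra generators of $R$ lying in $\fm$. Let $u$ be as in (2), positive on the homogeneous element $g_0\ne0$, and suppose that $A(u)\le0$. By Lemma~\ref{lem-lift}, $(u_\delta,f)$ is extremal for small $\delta$, and $u_\delta(f_i)=\ord_E(f_i)$.

Take any $n$ of the $\bar f_i$. Either they are algebraically dependent, or $g_0$ is algebraic over them. In both cases there is a nonzero weighted homogeneous polynomial $Q'$ in these $n$ variables with $Q'(\bar f)\in g_0G'$. For small $\delta$, the value $u_\delta(Q'(f))$ then exceeds the weight of $Q'$. Thus any $n$ of the initial forms of the $f_i$ for $u_\delta$ are algebraically dependent. This contradicts Step~3.\qedhere
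\end{step}
\end{proof}

\section{The Rational Chain Connectedness Theorem}

We now prove the local form of Theorem~\ref{thm-main}.

\begin{thm}\label{thm-local}
Let $(X,\Delta)$ be a pair, let $g\colon Y\to X$ be proper and birational, and let $P\in X$ be a closed point. Then $F=g^{-1}(P)$ is rationally chain connected modulo $\Nklt_Y$.
\end{thm}

We may assume that $n\ge2$, $X=\Spec R$ and $\dv\omega=-r\Delta$. We may also replace $Y$ by a higher model. So let $Y$ be the blow-up of an ideal containing an element $h$ such that $R_h$ is good. The theorem follows from two lemmas.

\begin{lem}\label{lem-join}
Let $v_0$ be a divisorial valuation with center $P$, and let $y\in F$ be a closed point. There is a valuation $u\ge v_0$ on $R$ with $A(u)\le A(v_0)$ whose center on $Y$ is joined to $y$ by a chain in $F$.
\end{lem}

\begin{lem}\label{lem-E}
Let $E$ be as in Proposition~\ref{prop-extremal}. Then every projective variety with function field $k(E)$ is rationally chain connected.
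\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Suppose first that $P\in\Nklt_X$. Let $\eps_0$ be as in Lemma~\ref{lem-nklt}~(i) for $Y$. By Lemma~\ref{lem-nklt}~(ii), there is a divisorial $v_0$ with center $P$ and $A(v_0)<\eps_0v_0(h)$. The valuation $u$ of Lemma~\ref{lem-join} then satisfies $A(u)<\eps_0u(h)$. So its center lies in $\Nklt_Y$, as required.

Otherwise, shrink $X$ so that $\Nklt_X=\emptyset$, extend $k$, and let $E$ be as in Proposition~\ref{prop-extremal}. Apply Lemma~\ref{lem-join} to $v_0=\ord_E$. By Proposition~\ref{prop-extremal}~(1), every point of $F$ is joined to the center of $E$ on $Y$. This center is the image of a projective model of $k(E)$, so it is rationally chain connected by Lemma~\ref{lem-E}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-join}]
Let $\Sigma$ be the set of closed points joined to $y$ by a chain in $F$. Any two divisorial valuations centered at a normal point of a variety are linearly comparable, by the Izumi--Rees theorem \cite{Ree}. So there is a divisorial valuation $v_y\ge v_0$ with center $y$.

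Let $\cH$ be the set of semivaluations $u\ge v_0$ on $R$ with $u(h)\le v_y(h)$ whose center on $Y$ meets $\Sigma$. It contains $v_y$. If the center of $u$ misses $\Sigma$, then so do the centers of all nearby semivaluations. So $\cH$ is compact.

Let $u\in\cH$, and let $D$ be a jet determinant formed from elements of $R$. By Lemma~\ref{lem-det}~(iii), $u(D)\ge v_0(D)$. By Lemma~\ref{lem-det}~(ii), the hypothesis \eqref{eq-hyp} holds for $\cT=\{(f,v_0(f))\}$ and $a=A(v_0)$. The semivaluations $w$ given by Proposition~\ref{prop-jet}~(ii) lie in $\cH$. Hence $u(df)\ge\sum\cH(f_i)-a$ for all $f\in R^n$, and Lemma~\ref{lem-bracket} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-E}]
\setcounter{step}{0}
We use the notation $G$, $L$ and $\bar\omega$ of Section~\ref{sec-extremal}. We do not know that $G$ is finitely generated, so we begin with a bound on its size.

Realize $E$ on a normal model that is projective over $X$. Choose an ample effective Cartier divisor $D_E\ge\dv(t)-E$ not containing $E$. If $f\in R$ and $\ord_Ef=j$, then $f/t^j$ is a section of $jD_E$. Hence
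\begin{equation}\label{eq-bounded}
G_j\subset H^0(E,jD_E)\,t^j.
\end{equation}
So $G$ lies in a finitely generated graded subalgebra of $L$. It follows that $G$ becomes finitely generated and good after inverting a suitable homogeneous element.

Suppose that some projective model of $k(E)$ is not rationally chain connected. We may take it to be normal. Let $z_1,\dots,z_d$ be a transcendence basis of the function field of the base in Theorem~\ref{thm-mrc}; here $d\ge1$. Let $V$ be the graph of the resulting rational map to $Z=\PP^d$. It satisfies (H), since a counterexample would spread out to horizontal rational curves meeting very general fibers.

Choose nonzero homogeneous $s_{\alpha i}\in G$ of equal degree that represent the Segre coordinates. From now on, $h\in G$ denotes a homogeneous common multiple of the $s_{\alpha i}$ such that $B=G_h$ is finitely generated and good. Let $B_0\subset G$ be generated by finitely many homogeneous elements $g_i$ of positive degree, and chosen so that it contains $\Xi$, the $s_{\alpha i}$ and the $h/s_{\alpha i}$, and so that $(B_0)_h=B$. We are now in the setting of Section~\ref{sec-horizontal}.

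By Proposition~\ref{prop-extremal}~(2), compactness, and the lower semicontinuity of $A$, there is a rational number $c_0>0$ such that
\begin{equation}\label{eq-klt}
A(u)\ge c_0u(h)\ge c_0u(s_{00})
\end{equation}
for every valuation $u$ of $L$ with $u\ge0$ on $B_0$. We will contradict this inequality.

\begin{step}[Valuations that cut out $G$]
Let $\cH$ be the hull, in $B$, of $(G\times\{0\})\cup\{(h,1),(h^{-1},-1)\}$. Its filtration is $\cF(f)=\sup\{j\mid f\in h^jG\}$. Let $\cS\subset\cH$ be the compact set of those $\nu$ with
\begin{equation}\label{eq-S}
\nu(W_1(f_0,\dots,f_n))\ge(n+1)\min_i\nu(f_i)\qquad(f_i\in B).
\end{equation}
We claim that every point $\nu$ given by Lemma~\ref{lem-peak} lies in $\cS$.

The operators $x^b\partial^{[b]}$ for the basis $(t,x_2,\dots,x_n)$ act on $k(E)((t))$ and preserve the degree in $t$. Taking leading terms in Lemma~\ref{lem-det}~(iii), we find that $W^r/\bar\omega^{N'}\in G$ for every Wronskian $W$ of homogeneous elements of $G$. So $\nu(W)\ge0$ for every Wronskian of elements of $G$.

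Let $c<\min\nu(f_i)$, and choose $\varphi$ with $\cH(\varphi f_i)>\nu(\varphi)+c$. By \eqref{eq-spectral}, the monomials of degree $m$ in the $\varphi f_i$ lie in $h^eG$, where $e=m(\nu(\varphi)+c)-O(1)$. So \eqref{eq-wronskian} gives $N'\nu(W_1(\varphi f))\ge Ne$. Letting $m\to\infty$, we get $\nu(W_1(f))\ge(n+1)c$. This proves the claim.

By the claim, $\cS(f)=\cH(f)$ for all $f\in B$. Thus, by \eqref{eq-spectral},
\begin{equation}\label{eq-power}
\cS(f)>0\ \Longrightarrow\ f^e\in G\text{ for all }e\gg0.
\end{equation}

We next describe the points $\nu\in\cS$. If $\nu$ had a nonzero kernel, we could take \'etale coordinates $x$ there with $x_1$ in the kernel. Then $(1,x_1/h^e,x_2,\dots,x_n)$ would violate \eqref{eq-S} for $e\gg0$. So $\nu$ is a valuation. By homogeneity, \eqref{eq-S} holds on $L$. Hence
\begin{equation}\label{eq-dx}
\nu(dx)\ge0\quad\text{whenever all }\nu(x_i)\ge0.
\end{equation}
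Let $\nu(\pi)>0$. Every form $d\log x$ is an integral combination of such forms whose entries have values in $[0,\nu(\pi)]$. Therefore $A(\nu)\le n\nu(\pi)$.

If the value group is dense, it follows that $A(\nu)\le0$. If it is discrete, the supremum defining $A(\nu)$ is attained by some $x$. By Lemma~\ref{lem-hasse}, the operators $x^b\partial^{[b]}$ then do not lower values. They separate monomials, so $\nu$ is monomial on $k[x]$. Hence $\nu$ is divisorial.
\end{step}

\begin{step}[Polydiscs of small cost]
For an admissible polydisc, put $\beta(\Pi)=\max_i\{-\Pi(g_i)/\deg g_i\}$. For a semivaluation $\gamma$ on $B$, define
\[
\operatorname{cost}(\gamma):=\inf_\Pi\{a(\Pi)+A(E)\beta(\Pi)\},
\]
where $\Pi$ runs over the admissible polydiscs at $\gamma$. The cost is homogeneous under scaling of $\gamma$. Let $\nu_\infty=-\deg_t$, and put $\cS'=\cS\cup\{\nu_\infty\}$. We claim that the cost is locally bounded above, and that it is less than any given $\eps>0$ on a neighborhood of $\cS'$.

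At any $\gamma_0$, take \'etale coordinates and $\rho\gg0$. Then the $z_i$ are units on the polydisc, and Lemma~\ref{lem-open} gives local boundedness.

At $\nu_\infty$, or at a point $\nu\in\cS$ with dense value group, use Lemma~\ref{lem-polydisc}. In the first case $\beta=1$, and $A(\nu_\infty)\le-A(E)$ by Lemma~\ref{lem-lift}~(i). In the second case $\beta\le0$ and $A(\nu)\le0$. In both cases the $z_i$ are units, and we conclude by Lemma~\ref{lem-open}.

Finally, let $\nu\in\cS$ be divisorial. Take \'etale coordinates $x$ on its valuation ring, with $x_1$ a uniformizer, and let all $\rho_i=\rho_0$ with $0<\rho_0<\nu(x_1)$. The $\partial^{[b]}$ preserve the valuation ring. So $\beta(\Pi)\le0$, and $a(\Pi)\le n\rho_0$ by \eqref{eq-dx}. Apply Lemma~\ref{lem-open} to a sufficiently large \'etale $k[x]$-subalgebra of the valuation ring. These bounds then persist near $\nu$, up to an arbitrarily small error.

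It remains to check admissibility near $\nu$. Write $z_i=x_1^{e_i}z'_i$ with $\nu(z'_i)=0$. For $\gamma$ near $\nu$, the $z'_i$ are units on $\Pi=(\gamma,x,\rho)$, their values are close to $0$, and $\Pi(x_1)=\rho_0$. Among the indices with minimal $e_j$, choose $j$ with minimal $\gamma(z'_j)$. Then $\Pi(z_i/z_j)\ge0$ for all $i$. This proves the claim.
\end{step}

\begin{step}[A curve of small cost]
Embed $\Spec B$ as a closed subvariety of an affine space, and let $D_0$ be the hyperplane at infinity. The set $\mathcal L$ of semivaluations on $B$ with $\gamma(D_0)=1$ is compact. Every point of $\cS'$ is a positive multiple of a point of $\mathcal L$.

Consider the functions $\gamma\mapsto\gamma(D)$, where $D$ is a $\QQ$-Cartier divisor supported on the boundary of some projective compactification of $\Spec B$. They form a $\QQ$-vector space that is closed under taking minima. It contains the functions $\min\{\gamma(f),j\gamma(D_0)\}$ for $f\in B$, so it separates the points of $\mathcal L$. By the Stone--Weierstrass theorem and Step~2, for any rational $\eps>0$ there is such a $D$ with
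\[
\gamma(D)>\max\{\operatorname{cost}(\gamma),0\}\quad\text{on }\mathcal L,\qquad
\nu(D)\le\eps\quad\text{on }\cS'.
\]
We may assume that the compactification is normal and maps to $Z$. Let $H$ be the pull-back of $\cO_Z(1)$. We claim that $D-c_0H$ is not pseudo-effective if $\eps$ is small.

The divisor $D$ is big, since it dominates a positive multiple of $D_0$. So if the claim fails, $2D-c_0H$ is big. For a large divisible $m$, there is then $f\ne0$ such that $f$ and $fz_1^{mc_0}$ are sections of $2mD$. Both lie in $B$ and have values at least $-2m\eps$ on $\cS'$. Multiply them by $h^{3m\eps}$ and take $e$-th powers with $e\gg0$. By \eqref{eq-power}, we obtain two elements of $G$. Their degrees are at most $em\eps(2+3\deg h)$, and their quotient is $z_1^{emc_0}$. Their top homogeneous components have the same quotient. Since $z_1\in k(E)$ is not constant, \eqref{eq-bounded} gives
\[
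c_0\le\eps(2+3\deg h)(D_E^{n-1}\cdot E).
\]
This is false for small $\eps$, which proves the claim.

By Theorem~\ref{thm-bdpp}, there is a covering family of curves on which $D-c_0H$ is negative. Let $\Gamma$ be the normalization of its geometric generic member. Then $L\subset k_1(\Gamma)$ and
\[
0\le D\cdot\Gamma<c_0\,H\cdot\Gamma.
\]
\end{step}

\begin{step}[Conclusion]
If $c\in\Gamma$ lies over the boundary, choose an admissible polydisc $\Pi_c$ with $a(\Pi_c)+A(E)\beta(\Pi_c)\le\gamma_c(D)$. At all other points take a standard polydisc, for which $a=\beta=0$. Put $\beta=\sum_c\beta(\Pi_c)$, and let $u$ be given by Proposition~\ref{prop-horizontal}. Then $u^{[\beta]}\ge0$ on $B_0$, and $u^{[\beta]}(s_{00})\ge H\cdot\Gamma$. By Lemma~\ref{lem-lift}~(i),
\[
A(u^{[\beta]})\le\sum_c\bigl(a(\Pi_c)+A(E)\beta(\Pi_c)\bigr)\le D\cdot\Gamma<c_0\,u^{[\beta]}(s_{00}).
\]
This contradicts \eqref{eq-klt}.\qedhere
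\end{step}
\end{proof}

\section{Proofs of the Results}\label{sec-proofs}

\begin{proof}[Proof of the assertions in Remark~\ref{rem-uklt}]
Closedness is part of Lemma~\ref{lem-nklt}. Suppose that a klt pair has a log resolution. Coordinates adapted to the normal crossing divisor at the center of a nontrivial valuation $v$ show that $A(v)>0$. So $\Nklt_X$ is empty. Conversely, a uniformly klt pair is clearly klt.

A strongly $F$-regular pair is klt \cite[Theorem 3.3]{HW}, and it remains strongly $F$-regular after adding a small multiple of an effective Cartier divisor \cite[Corollary 6.1]{SS}. Hence it is uniformly klt.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may assume that $S$ is affine and $f_*\cO_X=\cO_S$. Choose $\Delta_1\ge0$ such that $-(K_X+\Delta_1)$ is ample, and put $\Delta'=(1-\eps)\Delta+\eps\Delta_1$. Then $-(K_X+\Delta')$ is ample. Apply Lemma~\ref{lem-nklt}~(i) on a finite affine cover, with $h$ vanishing on $\Delta_1$. It shows that $\Nklt(X,\Delta')\subset\Nklt(X,\Delta)$ for small rational $\eps>0$. So we may assume that $\mathcal M=\cO_X(-r(K_X+\Delta))$ is very ample.

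Put
\[
X'=\Spec_X\bigoplus_{j\ge0}\mathcal M^j,\qquad
\widehat X=\Spec\bigoplus_{j\ge0}H^0(X,\mathcal M^j),\qquad
\widehat Y=Y\times_XX'.
\]
Then $\widehat X$ is normal, and $\widehat Y\to\widehat X$ is proper and birational. Its fiber over the vertex above $s\in S$ is the fiber of $f\circ g$ over $s$, up to nilpotents.

Let $\omega$ be a local generator of $\mathcal M^{-1}$, and let $t$ be the corresponding fiber coordinate on $X'$. The form $\widehat\omega=t\,(dt/t)^r\wedge\omega$ does not depend on $\omega$. It has no zeros on $X'$, hence none on $\widehat X$. So it defines a pair $(\widehat X,-\frac1r\dv\widehat\omega)$.

Let $v$ be a nontrivial valuation with a center on $X'$. Bases of the form $(t,x)$ show that
\[
A(v)\ge A(v|_{k(X)})+v(t)/r.
\]
If $v|_{k(X)}$ is trivial, then $v$ is centered where $X'$ is smooth and the boundary is $(1-1/r)\{t=0\}$, so $A(v)>0$. Hence $\Nklt_{\widehat Y}$ lies over $\Nklt(X,\Delta)$. The result now follows from Theorem~\ref{thm-local}.
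\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-klt}]
Apply Theorem~\ref{thm-main} with $S=X$ for (i), and with $S=\Spec k$ for (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-freg}]
A quasi-projective globally $F$-regular variety carries a boundary $\Delta$ such that $(X,\Delta)$ is a globally $F$-regular pair and $-(K_X+\Delta)$ is ample \cite[Theorem 4.3]{SS}. This applies in particular to affine strongly $F$-regular varieties. So both statements follow from Remark~\ref{rem-uklt} and Corollary~\ref{cor-klt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ext}]
The graph of the map is proper and birational over $X$. Its fibers are rationally chain connected and embed in the target, so they are points. By Zariski's main theorem, the graph is isomorphic to $X$.
\end{proof}

\end{document}
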